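\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\pw}{\mathsf{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[2]{\par\medskip\noindent\textit{Step #1.} (#2)\par\nopagebreak\smallskip\noindent}

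\title{Optimal strong approximation for the empirical process\\ of multidimensional diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The occupation measure of an ergodic diffusion in dimension $d\geq 2$ obeys uniform central limit theorems over larger classes of functions than the empirical measure of an iid sample. We determine how close it can be to its Gaussian limit. For elliptic diffusions on the torus or in $\R^d$, reversible or not, we construct one distribution-valued Brownian motion which approximates the centered occupation measure up to time $t$, uniformly over the functions of smoothness $\beta$ on a compact set. The error is of order $\log t$ if $\beta>d-2$, and of order $t^{1-\beta/(d-2)}$ if $d/2-1<\beta<d-2$. Neither order can be improved by any coupling. In particular, the Koml\'os--Major--Tusn\'ady rate for a single function is attained over entire H\"older balls, in the plane for every positive exponent. As applications we obtain a sup-norm Gaussian approximation of the kernel estimator of the invariant density, and we locate the Donsker threshold for Besov balls with integrability index below two, which answers a question of Deo.
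\end{abstract}

\section{Introduction}

Consider a stationary diffusion $X$ in dimension $d$ with invariant law $\mu$, and write
$$
S_t(f):=\int_0^t\big(f(X_s)-\mu(f)\big)\dd s,\qquad \G_t(f):=t^{-1/2}S_t(f).
$$
By a theorem of \citet{bhat82}, finitely many of these additive functionals behave on large time scales like Brownian motions $\W_t(f)$. Empirical process theory asks over which classes $\FF$ this is true uniformly, and with what error.

The first question has a different answer for diffusions than for independent observations. For $d=1$, every pregaussian class is Donsker \citep{vdvvz05}. The proof rests on local time, which is not available for $d\geq2$. \citet{rs10} asked how much of the additional regularity survives in higher dimension, and traced it in the bandwidths that are admissible for a smoothed version of $\G_t$. For diffusions on the torus, \citet{deo22} proved, building on \citet{nr20}, that H\"older and Sobolev balls of smoothness $\beta$ are Donsker if and only if $\beta>d/2-1$. The iid threshold is $d/2$. These are weak convergence results and give no rate.

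The strongest type of answer to the second question is a coupling. For partial sums of iid real variables with exponential moments, \citet{kmt75} achieve the optimal error $O(\log n)$. For dependent data, optimal rates are known for one or finitely many functions: see \citet{blw14} for Bernoulli shifts, \citet{mr15} for Markov chains and \citet{bs22} for regenerative processes. \citet{pb21} obtain the error $t^{1/4}\log t$ for a single functional of a general ergodic Markov process. For multivariate iid empirical processes indexed by infinite classes we refer to \citet{rio94}, \citet{kol94} and \citet{cy24}, and to \citet{beck85} for lower bounds. We know of no optimal rate for an infinite-dimensional class of functionals of a multidimensional diffusion.

Our main result gives such rates. We construct a single Brownian motion $\W$ such that, for every H\"older or Sobolev ball $\FF$ of smoothness $\beta$,
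\begin{equation}\label{eq:rate}
\E\sup_{s\leq t}\sup_{f\in\FF}\big|S_s(f)-\W_s(f)\big|\ \asymp\ r_\beta(t):=
\begin{cases}
\log t&\text{if }\beta>d-2,\\
t^{1-\beta/(d-2)}&\text{if }d/2-1<\beta<d-2,
\end{cases}
\end{equation}
and we show that no coupling does better (Theorems \ref{thm:lower} and \ref{thm:main}). This covers the whole Donsker range except the point $\beta=d-2$, where we determine the error up to a power of $\log t$. For iid samples the error is at least of order $n^{1-\beta/d}$ whenever $\beta<d$. In this sense the additional regularity of a diffusion is worth exactly two dimensions. The construction also approximates every individual function, with an error of $\log^{3/2}t$ times its Besov norm of order $d/2-2$ (Theorem \ref{thm:single}).

The usual reduction to independent blocks would treat the path as a sample of size $t$, whereas (\ref{eq:rate}) requires about $t^{d/(d-2)}$ Fourier modes to be coupled. We work instead with the approximating martingale in continuous time. A stochastic integral is Gaussian if its total quadratic variation is deterministic. We force this for all test functions at once, by letting the integrand solve a linear stochastic differential equation which conserves the variance. Every fluctuation of the quadratic variation is compensated by a small change of the integrand in the future, at a distance matched to its spatial frequency. An energy identity then controls the error.

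\section{Preliminaries}

\subsection{Notation and definitions}

Let $d\geq2$, and let $E$ be $\R^d$ or $\T^d=(\R/2\pi\Z)^d$. The process $X$ solves
$$
\dd X_t=b(X_t)\dd t+\sigma(X_t)\dd W_t
$$
in $E$, with a $d$-dimensional Wiener process $W$. Its generator is $A=\frac12\sum a_{ij}\partial_i\partial_j+b\cdot\nabla$, where $a=\sigma\sigma^\top$. On the torus put $C:=E$. In $\R^d$, let $C$ be a compact cube, which after rescaling lies in $(-\pi,\pi)^d$. By $\CC_C^\infty$ we denote the smooth functions supported in $C$. Restricting attention to smooth functions spares us the choice of versions.

We call $\FF\subset\CC_C^\infty$ a \emph{class of smoothness} $\beta>0$ if it is bounded in the Besov space $B^\beta_{2,\infty}$ and contains all $f\in\CC_C^\infty$ of sufficiently small $B^\beta_{\infty,1}$-norm. Examples are the balls of H\"older spaces, of Sobolev spaces $H^\beta$, and of $B^\beta_{u,v}$ with $u\geq2$. The supremum of the absolute value over $\FF$ is written $\|\cdot\|_\FF$.

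The functions $\phi_k(x)=\cos(k\cdot x)+\sin(k\cdot x)$, $k\in\Z^d$, form an orthonormal basis for the normalized Lebesgue measure on $(-\pi,\pi)^d$. The coefficients of $f$ are denoted $f_k$. Let $R_k$ be the largest power of two not exceeding $1+|k|$. The set $\{k:R_k=R\}$ is the \emph{shell} $R$, and sums over $R$ run over powers of two. Put
$$
\theta_R:=R^{d-1},\qquad
\kappa_R:=\begin{cases}R^{d-2}&\text{if }d\geq3,\\ 1+\log R&\text{if }d=2,\end{cases}
$$
and abbreviate $\theta_k=\theta_{R_k}$, $\kappa_k=\kappa_{R_k}$. Finally, let
$$
\|f\|_{(R)}:=\Big(\sum_{R_k=R}f_k^2\Big)^{1/2},\qquad
\|f\|_*:=\sum_R R^{-1}\kappa_R^{1/2}\|f\|_{(R)}.
$$
For $d\geq3$, $\|\cdot\|_*$ is the norm of $B^{d/2-2}_{2,1}$. On a class of smoothness $\beta$ we have $\|f\|_{(R)}\lesssim R^{-\beta}$. Constants hidden in $\lesssim$ may depend on the diffusion, on $C$ and on $\FF$. For random variables, $\|\cdot\|_p$ is the norm of $L^p(\P)$.

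\subsection{Assumptions}

The following two conditions are in force throughout.

\medskip\noindent
(I) \textit{Smoothness and ellipticity.} The coefficients $b$ and $\sigma$ are smooth, $a(x)$ is positive definite for every $x$, and $X$ is non-explosive and stationary with marginal law $\mu$.

\medskip\noindent
(II) \textit{Poisson equation.} There are a constant $c_0$ and a continuous function $V\geq1$ such that $\sup_{s\leq1}V(X_s)$ has a finite exponential moment, and for every bounded smooth $f$ there is a smooth function $Uf$ with
$$
AUf=\mu(f)-f,\quad \mu(Uf)=0,\quad |\sigma^\top\nabla Uf|\leq c_0\|f\|_{\sup},\quad |Uf|\leq V\|f\|_{\sup}.
$$

\begin{remark}
On the torus, (II) follows from (I) with constant $V$, by Doeblin's theorem and elliptic regularity. In $\R^d$, it holds for instance if $\sigma$ is the identity and
$$
\langle b(x)-b(y),x-y\rangle/|x-y|^2
$$
is bounded above, and is bounded above by a negative constant for large $|x-y|$. Indeed, Bismut's formula for $t\leq1$ and the Wasserstein contraction of \citet{ebe16} give $|\nabla P_tf|\lesssim t^{-1/2}\e^{-ct}\|f\|_{\sup}$ for the semigroup $(P_t)$. One can then take $Uf=\int_0^\infty(P_tf-\mu(f))\dd t$ and $V(x)=c'(1+|x|)$. The drift need not be a gradient.
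\end{remark}

The function $Uf$ is unique, so that $U$ is linear. For if $Ag=0$, $|g|\lesssim V$ and $\sigma^\top\nabla g$ is bounded, then $t\mu(|\sigma^\top\nabla g|^2)=\E(g(X_t)-g(X_0))^2$ is bounded in $t$, and $g$ is constant.

We use two standard consequences of (I). First, $\mu$ has a smooth positive density $\varrho$. Second, the local maximum principle for the forward equation bounds the transition density by
\begin{equation}\label{eq:heat}
p_s(x,y)\lesssim(s\wedge1)^{-d/2},
\end{equation}
uniformly over $x\in E$ and $y$ in a compact set.

\subsection{The Gaussian limit}

The asymptotic covariance of $\G_t$ is
$$
\langle f,g\rangle_\G:=\int(\nabla Uf)^\top a\,\nabla Ug\,\dd\mu .
$$
An \emph{associated Brownian motion} is a centered Gaussian process $(\W_t(f))$, $t\geq0$, $f\in\CC_C^\infty$, which is continuous in $t$, linear and continuous in $f$, and has covariance $(s\wedge t)\langle f,g\rangle_\G$. By (II), $\|f\|_\G\leq c_0\|f\|_{\sup}$. In the other direction, one integration by parts in $\int (AUf)g\,\dd x$ shows that
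\begin{equation}\label{eq:varlower}
\Big|\int\big(f-\mu(f)\big)g\,\dd x\Big|\lesssim\|f\|_\G\|g\|_{H^1}
\end{equation}
for smooth $g$ supported in a fixed compact set.

\subsection{Martingale inequalities}

For a continuous martingale $N$ with $N_0=0$ in a Euclidean space,
\begin{equation}\label{eq:bdg}
\big\|\sup_s|N_s|\big\|_p\leq c\sqrt p\,\big\|\langle N\rangle_\infty^{1/2}\big\|_p,\qquad p\geq1,
\end{equation}
with $c$ independent of $p$ and of the dimension \citep{by82,ks91}. The \emph{energy inequality} \citep[Chapter VI]{dm82} concerns a continuous adapted increasing process $\Theta$ with $\Theta_0=0$. It states that if the conditional expectation of $\Theta_\infty-\Theta_s$ at time $s$ never exceeds $\lambda$, then $\E\exp(\Theta_\infty/(2\lambda))\leq2$, also conditionally on the initial $\sigma$-field.

Finally, if $\Theta^{(1)},\dots,\Theta^{(n)}\geq0$ is an adapted sequence and the conditional expectation of each $\exp(\Theta^{(m)}/\lambda)$ given the past is at most $2$, then $\E\exp(\sum_m\Theta^{(m)}/\lambda)\leq2^n$, and so
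\begin{equation}\label{eq:sumexp}
\Big\|\sum_m\Theta^{(m)}\Big\|_p\lesssim\lambda(n+p).
\end{equation}

\section{Obstructions to Gaussian approximation}

The two rates in (\ref{eq:rate}) come from two elementary facts. The occupation measure is positive, and it grows at bounded speed. The Gaussian process has neither property. The argument based on the second fact is classical and goes back to \citet{bar66}.

\begin{theorem}\label{thm:lower}
Let $\FF$ be a class of smoothness $\beta>d/2-1$, and let $\W$ be any associated Brownian motion on the same probability space as $X$. With the convention $r_{d-2}(t)=\log t$, there is a constant $c>0$ such that
$$
\liminf_{t\to\infty}\ \frac{1}{r_\beta(t)}\sup_{s\leq t}\|S_s-\W_s\|_\FF\ \geq\ c\qquad\text{a.s.}
$$
\end{theorem}

\begin{proof}
By monotonicity it suffices to consider integer $t$. Fix a non-constant $f\in\FF$. Then $\|f\|_\G>0$ by (\ref{eq:varlower}). Cut $[0,t]$ into intervals of length $\gamma\log t$. On each of them the increment of $S(f)$ is at most $2\gamma\|f\|_{\sup}\log t$. The increments of $\W(f)$ are independent, and each exceeds $\sqrt\gamma\,\|f\|_\G\log t$ with probability $\gtrsim(t\log t)^{-1/2}$. The probability that none of them does so is summable in $t$. For small $\gamma$, the Borel--Cantelli lemma gives the lower bound $c\log t$.

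Now let $\beta<d-2$ and $\ep:=t^{-1/(d-2)}$. Let $g_1,\dots,g_n\in\CC_C^\infty$, $n\asymp\ep^{-d}$, be disjointly supported translates of $g(\cdot/\ep)$, where $0\leq g\leq1$ is a fixed smooth bump function. By (\ref{eq:varlower}), $\|g_i\|_\G\gtrsim\ep^{d/2+1}$ for large $t$. Thus $\W_t(g_i)$ has standard deviation $\gtrsim\sqrt t\,\ep^{d/2+1}=t\ep^d$, while $t\mu(g_i)\lesssim t\ep^d$. With $g_I:=\sum_{i\in I}g_i$, the variable
$$
\Xi:=\max_{I\subset\{1,\dots,n\}}\big(-\W_t(g_I)-t\mu(g_I)\big)=\sum_{i}\big(-\W_t(g_i)-t\mu(g_i)\big)_+
$$
therefore satisfies $\E\,\Xi\gtrsim t$. Each $\W_t(g_I)$ has variance at most $c_0^2t$, so Gaussian concentration gives $\P(\Xi\leq\E\,\Xi/2)\leq\e^{-ct}$. Interpolation between $\|g_I\|_{\sup}\leq1$ and $\|g_I\|_{\CC^m}\lesssim\ep^{-m}$, $m>\beta$, shows that $c\ep^\beta g_I\in\FF$ for all $I$. Since $S_t(g_I)\geq-t\mu(g_I)$, we obtain $\|S_t-\W_t\|_\FF\geq c\ep^\beta\,\Xi$. Another application of the Borel--Cantelli lemma finishes the proof.
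\end{proof}

\begin{remark}
For $n$ iid observations from $\mu$, the Gaussian variable attached to $g_i$ has standard deviation of order $(n\ep^d)^{1/2}$. The same argument with $\ep=n^{-1/d}$ gives the lower bound $n^{1-\beta/d}$ quoted in the Introduction.
\end{remark}

\section{An intermediate martingale and its Gaussian coupling}

On the torus let $\zeta\equiv1$ and $\cI:=\Z^d\setminus\{0\}$. In $\R^d$, let $\cI:=\Z^d$, and let $\zeta$ be smooth, equal to one on $C$ and compactly supported in $(-\pi,\pi)^d$. Denote the support of $\zeta$ by $D$. Let $\hat W^j$, $j\in\Z^d$, be independent real Wiener processes, independent of $X$. For $k\in\cI$ put $\xi_k:=R_k\,\sigma^\top\nabla U(\zeta\phi_k)$ and
$$
M^k_t:=\int_0^t\xi_k(X_s)\cdot\dd W_s+R_k\sum_{j\in\Z^d}R_j^{-1}\big((1-\zeta)\phi_k\big)_j\,\hat W^j_t .
$$
We write $M(h)=\sum_kh_kM^k$. The second term only serves to make the covariance non-degenerate. If $f\in\CC_C^\infty$, then $\zeta f=f$ and $(1-\zeta)f=0$, so that It\^o's formula gives
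\begin{equation}\label{eq:dynkin}
S_t(f)=M_t(h^f)+Uf(X_0)-Uf(X_t),\qquad h^f:=(f_k/R_k)_{k\in\cI},
\end{equation}
and $\E M_1(h^f)^2=\|f\|_\G^2$. Define symmetric matrices by
$$
\Sigma_{kl}:=\E M_1^kM_1^l,\qquad \Gamma_{kl}:=U(\xi_k\cdot\xi_l),\qquad n^i_{kl}:=(\sigma^\top\nabla\Gamma_{kl})_i,\quad i=1,\dots,d.
$$
A second application of It\^o's formula describes the fluctuations of the bracket:
\begin{equation}\label{eq:bracket}
\dd\langle M^k,M^l\rangle_s+\dd\Gamma_{kl}(X_s)=\Sigma_{kl}\,\dd s+\sum_i n^i_{kl}(X_s)\,\dd W^i_s.
\end{equation}

Let $[k,l]:=1+\min(|k-l|,|k+l|)$. Then $[k,l]\leq[k,j][j,l]$ and $R_k\lesssim[k,l]R_l$. Separating the ranges $|l|\leq|k|/2$, $|k|/2<|l|<2|k|$ and $|l|\geq2|k|$, one finds
\begin{align}
\sum_l[k,l]^{-2}R_l^{-\gamma}&\lesssim\kappa_kR_k^{-\gamma}\qquad\text{if }d-2<\gamma<d,\label{eq:sum2}\\
\sum_l[k,l]^{-1}R_l^{-\gamma}&\lesssim\theta_kR_k^{-\gamma}\qquad\text{if }d-1<\gamma<d.\label{eq:sum1}
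\end{align}
The next lemma contains the analytic input and is proved in the Appendix. We write $\theta$ for the diagonal matrix with entries $\theta_k$.

\begin{lemma}\label{lem:structure}
Restrict all vectors and matrices to $\{k\in\cI:R_k\leq N\}$. The following bounds hold uniformly in $N$.
\begin{itemize}
\item[(a)] $\dd\langle M^k\rangle_s/\dd s\lesssim1$, and $|Uf|\lesssim V\|f\|_*$ for $f\in\CC_C^\infty$.
\item[(b)] $\langle h,\Sigma h\rangle\asymp|h|^2$ and $|(\Sigma^{-1})_{kl}|\lesssim[k,l]^{-2d-1}$.
\item[(c)] $|\langle h,\Gamma h\rangle|\lesssim\sum_k(\kappa_k+V)h_k^2$.
\item[(d)] $|n^i_{kl}|\lesssim[k,l]^{-1}$ and $|\theta^{-1/2}n^ih|\lesssim|\theta^{1/2}h|$.
\item[(e)] $\int_D(n^ih)_l^2\,\dd x+\sup_{E\setminus D}(n^ih)_l^2\lesssim\sum_k[k,l]^{-2}h_k^2$.
\end{itemize}
\end{lemma}

\subsection*{Constructing the coupling}

For an integer $T\geq3$ put
$$
\Lambda:=\log T,\qquad\Omega_T:=\Big\{\sup_{s\leq T}V(X_s)<c_1\Lambda\Big\}.
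$$
By (II) and stationarity we can fix $c_1$ such that $\P(\Omega_T^c)\lesssim T^{-4}$. On the torus, $\Omega_T$ can be taken to be the whole space.

\begin{theorem}\label{thm:mart}
On an extension of the probability space there is a Brownian motion $(B_t^k)_{t\leq T,k\in\cI}$ with covariance matrix $\Sigma$, independent of $X_0$, such that
$$
\Delta_t(h):=\one_{\Omega_T}\sup_{s\leq t}|M_s(h)-B_s(h)|
$$
satisfies the following bounds, with constants independent of $T$, $t$, $p$, $R$ and $h$.
\begin{itemize}
\item[(i)] If $h$ is a unit vector supported in the shell $R$, $t\leq T$ and $p\geq1$, then
$$
\|\Delta_t(h)\|_p\lesssim q\sqrt{q\kappa_R+\Lambda},\qquad\text{where }q:=p+\log(\e+t/\kappa_R).
$$
\item[(ii)] If $h$ is a coordinate vector in the shell $R$, then
$$
\|\Delta_T(h)\|_{2\Lambda}\lesssim\Lambda\sqrt{\kappa_R(1+\log R)}.
$$
\end{itemize}
\end{theorem}

The principle that adapted integrands with a deterministic Gram matrix produce Gaussian integrals is well known. It underlies the random rotations of \citet{uz95}, and related corrections of a martingale's covariance are used by \citet{emz20} in the high-dimensional CLT. The telescoping in (\ref{eq:Phi}) below is modeled on the paraproduct of \citet{bony81}.

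\begin{proof}
It suffices to treat the coordinates with $R_k\leq N$, with constants independent of $N$. Indeed, the joint laws of $(X,M,B)$ are then tight in the product topology as $N\to\infty$. Every limit point has the required marginals and independence, and the bounds persist because $\Delta_t(h)$ is lower semicontinuous. Let $H$ be the Euclidean space spanned by these coordinates.

\step{I}{The equation for the integrand}
Let $\rho:=T\wedge\inf\{s:V(X_s)\geq c_1\Lambda\}$. Everything below is defined for $s\leq\rho$. Write $\Gamma_s=\Gamma(X_s)$ and $n^i_s=n^i(X_s)$, but put $\Gamma_0=0$ on $\{\rho=0\}$. Let $\tau$ be the diagonal matrix with entries
$$
\tau_k:=c_2(\kappa_k+\Lambda).
$$
By Lemma \ref{lem:structure}(c) we can fix $c_2\geq1$ such that $-\tau/2\leq\Gamma_s\leq\tau/2$.

A \emph{state} is a pair $\psi=(y,\chi)$. Here $y\in H$ is the current integrand. The \emph{plan} $\chi:[0,\infty)\to H$ is a function which is constant on each interval $[m,m+1)$, $m\in\Z$, and vanishes on $[T,\infty)$. The states form a finite-dimensional space. On it we define the non-negative quadratic forms
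\begin{align*}
Q_s(\psi)&:=\langle y,(\tau+\Gamma_s)y\rangle+\int_s^T|\Sigma^{1/2}\chi(u)|^2\dd u,\\
O_s(\psi)&:=\frac{\dd\langle M(y)\rangle_s}{\dd s}+|\Sigma^{1/2}(\chi(s)-y)|^2 .
\end{align*}
They will be the variance that remains to be spent and the rate at which it is spent. We denote the polarization of $Q_s$ by $Q_s(\cdot,\cdot)$.

For $j\in\Z$ define $Y_s^j\psi\in H$ as follows. If $2^j\theta_l<\tau_l$, its $l$-th coordinate is $y_l$. Otherwise it is the mean of $\chi_l$ over the window
$$
I_s^{j,l}:=\lceil s\rceil+[2^j\theta_l,\,2^{j+1}\theta_l),
$$
which has integer endpoints. Thus $Y_s^j\psi=y$ for very negative $j$, and $Y_s^j\psi=0$ for large $j$. Put $Z_s^j:=2^{j/2}\theta^{1/2}Y_s^j$. For fixed $l$ the windows are disjoint, and the numbers $2^j\theta_l$ below $\tau_l$ sum to at most $2\tau_l$. Hence
\begin{equation}\label{eq:bessel}
\sum_j|Z_s^j\psi|^2\lesssim Q_s(\psi).
\end{equation}
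With $\delta_s^j:=\frac12(Y_s^{j-1}-Y_s^{j+1})$, consider the non-symmetric bilinear forms
\begin{equation}\label{eq:Phi}
\Phi_s^i(\psi,\psi'):=\sum_j\big\langle n_s^i\,\delta_s^j\psi,\ Y_s^j\psi'\big\rangle .
\end{equation}
For $\psi'=\psi$ the sum telescopes to $\frac12\langle y,n_s^iy\rangle$. By polarization,
\begin{equation}\label{eq:split}
\Phi_s^i(\psi,\psi')+\Phi_s^i(\psi',\psi)=\langle y,n_s^iy'\rangle .
\end{equation}

We represent these forms as $\Phi_s^i(\psi,\psi')=Q_s(J_s^i\psi,\psi')$ with the following linear maps $J_s^i$. The first component of $J_s^i\psi$ is $(\tau+\Gamma_s)^{-1}$ applied to the vector with coordinates $\sum_{j:2^j\theta_l<\tau_l}(n_s^i\delta_s^j\psi)_l$. Its plan, which we write as $(J_s^i\psi)(u)$, is given for $u<T$ by
\begin{equation}\label{eq:plan}
\big(\Sigma\,(J_s^i\psi)(u)\big)_l=\sum_{j:\,2^j\theta_l\geq\tau_l}\frac{(n_s^i\delta_s^j\psi)_l}{2^j\theta_l}\,\one\{u\in I_s^{j,l}\}.
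\end{equation}
Taking $\psi'=J_s^i\psi$ in (\ref{eq:Phi}) and using the Cauchy--Schwarz inequality and (\ref{eq:bessel}), we get
\begin{equation}\label{eq:Jbound}
Q_s(J_s^i\psi)\lesssim\sum_j2^{-j}\big|\theta^{-1/2}n_s^i\delta_s^j\psi\big|^2 .
\end{equation}

Finally, let $G_s\psi:=\big((\tau+\Gamma_s)^{-1}\Sigma(\chi(s)-y),\,0\big)$. Given a deterministic plan $\varphi$, let $\psi_s=(y_s,\chi_s)$ solve
\begin{equation}\label{eq:sde}
\dd\psi_s=G_s\psi_s\,\dd s+\sum_i(J_s^i)^2\psi_s\,\dd s-\sum_iJ_s^i\psi_s\,\dd W_s^i,\qquad\psi_0=(0,\varphi).
\end{equation}
This is a finite-dimensional linear equation with bounded adapted coefficients. Its solution is linear in $\varphi$, and its supremum has moments of all orders.

\step{II}{The energy identity and the definition of $B$}
For a fixed state $\psi$, (\ref{eq:bracket}) gives
$$
\dd Q_s(\psi)=\big(|\Sigma^{1/2}y|^2-|\Sigma^{1/2}\chi(s)|^2\big)\dd s-\dd\langle M(y)\rangle_s+\sum_i\langle y,n_s^iy\rangle\dd W_s^i .
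$$
Since $Q_s(\psi,G_s\psi)=\langle y,\Sigma(\chi(s)-y)\rangle$, this reads
\begin{equation}\label{eq:dQ}
\dd Q_s(\psi)+2Q_s(\psi,G_s\psi)\dd s=-O_s(\psi)\dd s+\sum_i\langle y,n_s^iy\rangle\dd W_s^i .
\end{equation}

Let $\bar\psi$ be a fixed state with $G_s\bar\psi=0$ on the time interval considered, and let $\eta_s:=\psi_s-\bar\psi$. We apply It\^o's formula to $Q_s(\eta_s)$, using (\ref{eq:dQ}) and (\ref{eq:split}), and drop the indices $s$ and $i$. The coefficient of $\dd W^i$ is
$$
2Q(J\eta,\eta)-2Q(J\psi,\eta)=-2\Phi(\bar\psi,\eta).
$$
The drift is $-O(\eta)$ plus the sum over $i$ of
$$
2Q(\eta,J^2\psi)+Q(J\psi)-2\big[Q(J\eta,J\psi)+Q(J^2\psi,\eta)\big]=Q(J\bar\psi)-Q(J\eta),
$$
where the square bracket comes from the covariation of $Q$ and $\eta$. Consequently,
\begin{align}
\cE_s&:=Q_s(\eta_s)+\int_0^s\Big(O_r(\eta_r)+\sum_iQ_r(J_r^i\eta_r)\Big)\dd r\nonumber\\
&\phantom{:}=Q_0(\eta_0)+\sum_i\int_0^sQ_r(J_r^i\bar\psi)\,\dd r-2\sum_i\int_0^s\Phi_r^i(\bar\psi,\eta_r)\,\dd W_r^i.\label{eq:energy}
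\end{align}

Take Wiener processes $\tilde W^0,\dots,\tilde W^d$ and a standard normal vector $\mathsf N$ of the appropriate dimensions, independent of each other and of everything else. Regarding $Q_s$ as a matrix, define
\begin{align*}
B[\varphi]:={}&\int_0^\rho y_s\cdot\dd M_s+\int_0^\rho\Sigma^{1/2}(\chi_s(s)-y_s)\cdot\dd\tilde W_s^0\\
&+\sum_{i=1}^d\int_0^\rho Q_s^{1/2}J_s^i\psi_s\cdot\dd\tilde W_s^i+Q_\rho^{1/2}\psi_\rho\cdot\mathsf N .
\end{align*}
Let $L_s$ be the sum of the stochastic integrals up to time $s\wedge\rho$. By (\ref{eq:energy}) with $\bar\psi=0$,
$$
\langle L\rangle_s+Q_s(\psi_s)=\int_0^T|\Sigma^{1/2}\varphi(u)|^2\dd u,\qquad s\leq\rho .
$$
So $\exp(\mathrm i\lambda L+\lambda^2\langle L\rangle/2)$ is a bounded martingale for every $\lambda\in\R$. It follows that, on $\{s\leq\rho\}$ and given the past at time $s$, the variable $B[\varphi]-L_s$ is centered Gaussian with variance $Q_s(\psi_s)$. Take $s=0$ and recall that $B[\varphi]$ is linear in $\varphi$. We see that
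$$
B_t(h):=B[\one_{[0,t)}h],\qquad t=0,1,\dots,T,
$$
is a Gaussian random walk with covariance $\Sigma$, independent of $X_0$. We interpolate it by independent Brownian bridges.

\step{III}{Reduction of the error to the energy}
Fix a unit vector $h$ in the shell $R$ and an integer $t\leq T$, and write $\tau_R$ for the value of $\tau_k$ on this shell. Take $\varphi=\one_{[0,t)}h$ and $\bar\psi=(h,\varphi)$. Then $G_s\bar\psi=0$ for $s<t$, so (\ref{eq:energy}) holds up to $\nu:=t\wedge\rho$. Moreover, $Q_0(\eta_0)\leq3\tau_R/2$. Put
$$
\cE^*:=\sup_{s\leq\nu}\cE_s,\qquad
\cA:=\sum_i\int_0^\nu Q_s(J_s^i\bar\psi)\dd s,\qquad
\cR:=\sum_i\int_0^\nu\Phi_s^i(\bar\psi,\eta_s)^2\dd s .
$$
The bracket of $L-M(h)$ at time $\nu$ is
\begin{equation}\label{eq:dissip}
\int_0^\nu\Big(O_s(\eta_s)+\sum_iQ_s(J_s^i\psi_s)\Big)\dd s\leq2\cE^*+2\cA .
\end{equation}
On $\{t\leq\rho\}\supset\Omega_T$, the remainder $B_t(h)-L_t$ is conditionally Gaussian with variance $Q_t(\psi_t)\leq2\cE^*+3\tau_R$. Hence (\ref{eq:bdg}) and (\ref{eq:energy}) yield, for $p\geq1$,
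\begin{align}
\big\|\one_{\Omega_T}(B_t(h)-M_t(h))\big\|_{2p}&\lesssim\sqrt p\,\|\cE^*+\cA+\tau_R\|_p^{1/2},\label{eq:err}\\
\|\cE^*\|_p&\lesssim\tau_R+\|\cA\|_p+\sqrt p\,\|\cR^{1/2}\|_p.\label{eq:Ebound}
\end{align}

To estimate $\cA$, let $\alpha_s:=\tau_R+t-\lceil s\rceil$. The vector $Y_s^j\bar\psi$ is a multiple of $h$ with a factor in $[0,1]$. The factor is $1$ if $2^j\theta_R<\alpha_s/4$, and it is $0$ if $2^j\theta_R\geq\alpha_s$. So $\delta_s^j\bar\psi$ vanishes unless $j$ belongs to the four-element set
$$
\cJ_s:=\{j:\ \alpha_s/8\leq2^j\theta_R<2\alpha_s\}.
$$
By (\ref{eq:Jbound}),
\begin{equation}\label{eq:F}
\sum_iQ_s(J_s^i\bar\psi)\lesssim\frac{F(X_s)}{\alpha_s},\qquad F:=\theta_R\sum_i|\theta^{-1/2}n^ih|^2 .
\end{equation}
We cut $(0,t]$ into the intervals $\Pi_m:=\{s:2^m\tau_R\leq\alpha_s<2^{m+1}\tau_R\}$, $m\geq0$. The length of $\Pi_m$ is at most $2^{m+1}\tau_R$, and at most $1+\log_2(1+t/\tau_R)$ of them are non-empty.

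\step{IV}{Proof of (i)}
Lemma \ref{lem:structure}(d) gives $F\lesssim\theta_R^2\leq\kappa_RR^d$. Lemma \ref{lem:structure}(e) and (\ref{eq:sum2}) with $\gamma=d-1$ give $\int_DF\,\dd x+\sup_{E\setminus D}F\lesssim\kappa_R$. Together with (\ref{eq:heat}), this implies
$$
\sup_x\int_0^\lambda P_sF(x)\,\dd s\lesssim\kappa_R\int_0^\lambda\min\big(R^d,(s\wedge1)^{-d/2}\big)\dd s\lesssim\kappa_R(\kappa_R+\lambda).
$$
As $\tau_R\geq\kappa_R$, the energy inequality applies to each $\int_{\Pi_m}F(X_s)\alpha_s^{-1}\dd s$, with a constant of order $\kappa_R$. By (\ref{eq:sumexp}),
$$
\|\cA\|_p\lesssim\kappa_R\big(p+\log(\e+t/\kappa_R)\big).
$$
Since $\Phi_s^i(\bar\psi,\eta_s)^2\leq Q_s(J_s^i\bar\psi)Q_s(\eta_s)$, we have $\cR\leq\cE^*\cA$. Thus $\|\cR^{1/2}\|_p\leq\|\cE^*\|_p^{1/2}\|\cA\|_p^{1/2}$, and (\ref{eq:Ebound}) gives $\|\cE^*\|_p\lesssim\tau_R+p\|\cA\|_p$.

Now let $t$ and $q$ be as in (i). By (\ref{eq:err}), the error at any integer time up to $t$ has $L^q$-norm $\lesssim\sqrt{q\tau_R}+q\sqrt{q\kappa_R}$. We use this at the multiples of $\lceil\tau_R\rceil$ in $[0,t]$, of which there are at most $\e^q$. Between two such times, the conditional expected increments of $\langle M(h)\rangle$, stopped at $\rho$, are $\lesssim\tau_R$ by (\ref{eq:bracket}). By the energy inequality and (\ref{eq:bdg}), the oscillation of $M(h)$ there has $L^q$-norm $\lesssim q\sqrt{\tau_R}$ on $\Omega_T$. The same holds for $B(h)$. Taking the maximum of at most $\e^q$ variables costs a factor $\e$ in $L^q$, and (i) follows.

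\step{V}{Proof of (ii)}
The bound $\cR\leq\cE^*\cA$ ignores that corrections made in different intervals $\Pi_m$ are nearly orthogonal. We now exploit this. Let $h$ be the $k$-th coordinate vector, $R=R_k$ and $p=\Lambda$, and let $t\leq T$ be an integer. By Lemma \ref{lem:structure}(d) and (\ref{eq:sum2}) we have $F\lesssim\kappa_R$, and so $\cA\lesssim\kappa_R\Lambda$. We claim that
\begin{equation}\label{eq:claim}
\|\cR\|_p\lesssim\kappa_R(1+\log R)\|\cE^*\|_p+\kappa_R^2\Lambda .
\end{equation}
Granting this, (\ref{eq:Ebound}) gives $\|\cE^*\|_p\lesssim\kappa_R(1+\log R)\Lambda$, and (\ref{eq:err}) gives the bound of (ii) at time $t$. By Lemma \ref{lem:structure}(a), the oscillations over unit intervals have $L^{2\Lambda}$-norm $\lesssim\sqrt\Lambda$. The maximum over $T$ terms costs the factor $T^{1/(2\Lambda)}=\sqrt\e$. So only (\ref{eq:claim}) remains to be shown.

Let $\alpha_*:=16c_2\Lambda\theta_R^2$. Since $\tau_R\geq\Lambda$, (\ref{eq:F}) shows that the times with $\alpha_s<\alpha_*$ contribute $\lesssim\kappa_R(1+\log R)\cE^*$ to $\cR$. From now on let $\alpha_s\geq\alpha_*$ and $j\in\cJ_s$. Then $2^j\theta_l\geq2c_2\Lambda\theta_l\geq\tau_l$ for all $l$, so $Z_s^j$ acts on plans only. Put
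$$
N_s:=R\,(\alpha_s/\alpha_*)^{1/(2d-2)},
$$
and let $|\cdot|_s$ be the Euclidean norm of the coordinates with $R_l\leq N_s$. We have
$$
|\Phi_s^i(\bar\psi,\eta_s)|\lesssim\sum_{j\in\cJ_s}2^{-j/2}\sum_l[k,l]^{-1}\theta_l^{-1/2}\big|(Z_s^j\eta_s)_l\big| .
$$
Apply the Cauchy--Schwarz inequality and (\ref{eq:sum2}), with $\gamma=d-3/2$ for $R_l>N_s$ and with $\gamma=d-1$ for $R_l\leq N_s$. In view of (\ref{eq:bessel}), the result is
\begin{equation}\label{eq:lowhigh}
\Phi_s^i(\bar\psi,\eta_s)^2\lesssim\frac{\kappa_R}{\alpha_s}\Big((R/N_s)^{1/2}\cE^*+\sum_{j\in\cJ_s}|Z_s^j\eta_s|_s^2\Big).
\end{equation}
For every $\gamma>0$,
\begin{equation}\label{eq:integrable}
\int_{\{\alpha_s\geq\alpha_*\}}(\alpha_*/\alpha_s)^\gamma\,\frac{\dd s}{\alpha_s}\lesssim1 .
\end{equation}
So the first term in (\ref{eq:lowhigh}) contributes $\lesssim\kappa_R\cE^*$ to $\cR$. For the second term, use (\ref{eq:sde}) to write the plan of $\eta_{s\wedge\nu}$ as $\chi_s'+\chi_s''$, where
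\begin{align*}
\chi_s'(u)&:=-\sum_i\int_0^{s\wedge\nu}(J_r^i\bar\psi)(u)\,\dd W_r^i,\\
\chi_s''(u)&:=-\sum_i\int_0^{s\wedge\nu}(J_r^i\eta_r)(u)\,\dd W_r^i+\sum_i\int_0^{s\wedge\nu}\big((J_r^i)^2\psi_r\big)(u)\,\dd r .
\end{align*}

\emph{The first order term.} At most one summand in (\ref{eq:plan}) is non-zero. For $\psi=\bar\psi$ and time $r$, it is $\lesssim\theta_R\alpha_r^{-1}[k,l]^{-1}\theta_l^{-1}$. Replacing $l$ by $l'$ changes this bound by a factor $\lesssim[l,l']^d$. By Lemma \ref{lem:structure}(b), the same bound therefore holds for the $l$-th coordinate of $(J_r^i\bar\psi)(u)$. With (\ref{eq:sum2}) we obtain
$$
|Z_s^jJ_r^i\bar\psi|^2\lesssim2^j\theta_R^2\alpha_r^{-2}\sum_l[k,l]^{-2}\theta_l^{-1}\lesssim\kappa_R\,\alpha_s/\alpha_r^2 .
$$
Define $m(s)$ by $s\in\Pi_{m(s)}$. Splitting the stochastic integral along the intervals $\Pi_m$ gives
$$
(Z_s^j\chi_s')_{j\in\cJ_s}=\sum_{m\geq m(s)}2^{-(m-m(s))/2}H_{s,m},
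$$
where $H_{s,m}$ is a stochastic integral over a part of $\Pi_m$ with bracket $\lesssim\kappa_R$. By the Cauchy--Schwarz inequality,
$$
\int\sum_{j\in\cJ_s}|Z_s^j\chi_s'|^2\frac{\dd s}{\alpha_s}\lesssim\sum_m\Theta^{(m)},\qquad
\Theta^{(m)}:=\int_{\{m(s)\leq m\}}2^{-(m-m(s))/2}|H_{s,m}|^2\frac{\dd s}{\alpha_s},
$$
both integrals being restricted to $\{\alpha_s\geq\alpha_*\}$. The variable $\Theta^{(m)}$ is known at the end of $\Pi_m$, and the weights in its definition have bounded total mass. By Jensen's inequality and (\ref{eq:bdg}), there is $c>0$ such that $\exp(c\Theta^{(m)}/\kappa_R)$ has conditional expectation at most $2$ at the beginning of $\Pi_m$. Now (\ref{eq:sumexp}) gives $\|\sum_m\Theta^{(m)}\|_p\lesssim\kappa_R\Lambda$. Thus $\chi'$ contributes $\lesssim\kappa_R^2\Lambda$ to $\|\cR\|_p$.

\emph{The higher order term.} For any state $\psi$ and any $j'\in\Z$, Lemma \ref{lem:structure}(d) gives
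$$
2^{j'/2}|\theta^{-1/2}n_r^i\delta_r^{j'}\psi|\lesssim|Z_r^{j'-1}\psi|+|Z_r^{j'+1}\psi| .
$$
If $u\in I_r^{j',l}$, then $2^{j'}\theta_l\asymp u-\lceil r\rceil$. Also, $\theta^{-1}\Sigma^{-1}\theta$ is bounded by Lemma \ref{lem:structure}(b). Hence (\ref{eq:plan}) and (\ref{eq:bessel}) imply
$$
\big|\theta^{-1}(J_r^i\psi)(u)\big|^2\lesssim(u-\lceil r\rceil)^{-3}Q_r(\psi),\qquad u>\lceil r\rceil .
$$
We apply this to the states $\eta_r$ and $J_r^i\psi_r$. Use (\ref{eq:bdg}) for the stochastic integral in $\chi''_s$, and the Cauchy--Schwarz inequality with (\ref{eq:dissip}) for the other integral. For $v\geq1$ and $u\geq\lceil s\rceil+v$ we get
$$
\big\|\,|\theta^{-1}\chi_s''(u)|\,\big\|_{2p}\lesssim\sqrt p\,v^{-1}\|\cE^*+\cA\|_p^{1/2}.
$$
On the shell $R'$, the vector $Z_s^j\chi_s''$ is $2^{j/2}\theta_{R'}^{3/2}$ times a mean of $\theta^{-1}\chi_s''(u)$ over such $u$, with $v=2^j\theta_{R'}$. Summing over $R'\leq N_s$, we find
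$$
\big\|\,|Z_s^j\chi_s''|_s^2\,\big\|_p\lesssim p\,2^{-j}N_s^{d-1}\|\cE^*+\cA\|_p\lesssim(\alpha_*/\alpha_s)^{1/2}\|\cE^*+\cA\|_p .
$$
By Minkowski's inequality and (\ref{eq:integrable}), $\chi''$ contributes $\lesssim\kappa_R\|\cE^*+\cA\|_p$ to $\|\cR\|_p$. This proves (\ref{eq:claim}).
\end{proof}

\section{Strong approximation of the empirical diffusion process}

We can now show that the lower bounds of Theorem \ref{thm:lower} are attained.

\begin{theorem}\label{thm:main}
On an extension of the probability space there is an associated Brownian motion $\W$ such that, for every class $\FF$ of smoothness $\beta>d/2-1$ with $\beta\neq d-2$,
$$
\E\sup_{s\leq t}\|S_s-\W_s\|_\FF\lesssim r_\beta(t),\qquad t\geq2 .
$$
If $\beta>d-2$, then also $\sup_{s\leq t}\|S_s-\W_s\|_\FF=O(\log t)$ almost surely. If $\beta=d-2>0$, the expectation is $O(\log^{5/2}t)$.
\end{theorem}

\begin{proof}
First fix an integer $T\geq3$, and let $B$ be given by Theorem \ref{thm:mart}. Then
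\begin{equation}\label{eq:defW}
\W_t^T(f):=B_t(h^f),\qquad t\leq T,
\end{equation}
is an associated Brownian motion on $[0,T]$. Let $\Delta_t^k$ denote $\Delta_t$ at the $k$-th coordinate vector. The class $\FF$ is bounded in $\|\cdot\|_*$, and the shell $R$ has $\lesssim R^d$ elements. By (\ref{eq:dynkin}), Lemma \ref{lem:structure}(a) and the Cauchy--Schwarz inequality in each shell, we have for $p\geq2$ and $1\leq t\leq T$
\begin{equation}\label{eq:shells}
\Big\|\one_{\Omega_T}\sup_{s\leq t}\|S_s-\W_s^T\|_\FF\Big\|_p\lesssim\Lambda+\sum_RR^{d/2-1-\beta}\max_{R_k=R}\|\Delta_t^k\|_p .
\end{equation}
Without the indicator, the same estimate and Doob's inequality bound the $L^2$-norm by $O(\sqrt T)$. So $\Omega_T^c$ contributes $O(1)$ to the expectation.

If $\beta>d-2$, Theorem \ref{thm:mart}(ii) makes the series converge, and
\begin{equation}\label{eq:smooth}
\Big\|\one_{\Omega_T}\sup_{s\leq T}\|S_s-\W_s^T\|_\FF\Big\|_{2\Lambda}\lesssim\Lambda .
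\end{equation}
If $\beta\leq d-2$, take $p=2$ and $R(t):=t^{1/(d-2)}$. For $R>R(t)$ use Doob's bound $\|\Delta_t^k\|_2\lesssim\sqrt t$, and for $R\leq R(t)$ use Theorem \ref{thm:mart}(i). Then the right-hand side of (\ref{eq:shells}) is
$$
\lesssim\ \Lambda^{3/2}+\sum_{R\leq R(t)}R^{d-2-\beta}\log^{3/2}\big(\e+t/R^{d-2}\big)+\sqrt t\,R(t)^{d/2-1-\beta}.
$$
This is $\lesssim\Lambda^{3/2}+r_\beta(t)$ if $\beta<d-2$, and $\lesssim\Lambda^{5/2}$ if $\beta=d-2$.

To remove the horizon, cut the time axis into consecutive blocks of lengths $T_n=2^{2^n}$, $n\geq1$. Given $X$, draw the Brownian motions of the blocks independently, the $n$-th one from the conditional law of $\W^{T_n}$ given the $n$-th piece of the path. Each is independent of the starting point of its piece. By the Markov property it is then independent of all earlier ones, so the concatenation $\W$ is an associated Brownian motion.

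If $t$ lies in the block $n\geq2$, then $T_{n-1}\leq t$ and $\log T_n\leq2\log t$. The bounds for the successive blocks grow at least geometrically, so they add up to the asserted bounds in expectation. Finally, let $\beta>d-2$. By (\ref{eq:smooth}) and Markov's inequality, the error on the $n$-th block exceeds a large multiple of $\log T_n$ with probability $\lesssim T_n^{-2}$. The almost sure bound follows from the Borel--Cantelli lemma.
\end{proof}

\begin{remark}
The shell $R$ contributes $\lesssim R^{d/2-1-\beta}$ to $\E\|\W_1\|_\FF$, so $\W_1$ is tight in $\ell^\infty(\FF)$. Thus $\FF$ is Donsker, and the Wasserstein distance between the laws of $\G_t$ and $\W_1$ is $O(t^{-1/2}r_\beta(t))$. For compactly supported classes, this includes the extension to non-periodic diffusions which was left open by \citet{deo22}.
\end{remark}

The coupling does not depend on the class. The next result allows one to apply it to other classes by a union bound or by chaining.

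\begin{theorem}\label{thm:single}
There is a constant $c$ such that, for all integers $T\geq3$, all $f\in\CC_C^\infty$ and all $x\geq0$, the process in (\ref{eq:defW}) satisfies
$$
\P\Big(\Omega_T\cap\Big\{\sup_{t\leq T}|S_t(f)-\W_t^T(f)|>c\,(x+\log T)^{3/2}\|f\|_*\Big\}\Big)\leq\e^{-x}.
$$
\end{theorem}

\begin{proof}
The part of $h^f$ in the shell $R$ has norm at most $R^{-1}\|f\|_{(R)}$. By (\ref{eq:dynkin}), Lemma \ref{lem:structure}(a) and Theorem \ref{thm:mart}(i), the supremum has $L^p$-norm $\lesssim(p+\Lambda)^{3/2}\|f\|_*$ on $\Omega_T$. Apply Markov's inequality with $p=x\vee1$.
\end{proof}

\begin{remark}
For $d\geq3$, the order $d/2-2$ of the Besov norm cannot be lowered. Otherwise the error at each bump $g_i$ in the proof of Theorem \ref{thm:lower} would be $o(\ep^2)$. But the error is at least of order $t\ep^d=\ep^2$ for a positive fraction of the bumps.
\end{remark}

\section{Examples}

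We first consider the kernel estimator of the invariant density. Let $K\neq0$ be smooth with compact support, $K_\ep:=\ep^{-d}K(\cdot/\ep)$, and
$$
\hat\varrho_{T,\ep}(x):=\frac1T\int_0^TK_\ep(x-X_s)\,\dd s .
$$
Let $C_0$ be a compact subset of the interior of $C$, and let $\ep_0<1/2$ be so small that $K_\ep(x-\cdot)\in\CC_C^\infty$ for $x\in C_0$ and $\ep\leq\ep_0$. Put $\omega(\ep):=\ep^{2-d}$ if $d\geq3$, and $\omega(\ep):=\log^{3/2}(1/\ep)$ if $d=2$.

\begin{corollary}
As $T\to\infty$,
$$
\sup_{1/T\leq\ep\leq\ep_0}\ \sup_{x\in C_0}\ \frac{1}{\omega(\ep)}\Big|\hat\varrho_{T,\ep}(x)-\E\hat\varrho_{T,\ep}(x)-\frac1T\W_T^T\big(K_\ep(x-\cdot)\big)\Big|=O_\P\Big(\frac{\log^{3/2}T}{T}\Big).
$$
\end{corollary}

\begin{proof}
For $f=K_\ep(x-\cdot)$ we have $\|f\|_{(R)}\lesssim R^{d/2}(1+\ep R)^{-d}$, and hence $\|f\|_*\lesssim\omega(\ep)$. These functions have a $1$-net in the norm of $H^d$ whose size is polynomial in $T$. Apply Theorem \ref{thm:single} on the net, and (\ref{eq:smooth}) with $\beta=d$ to the differences.
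\end{proof}

By (\ref{eq:varlower}), the Gaussian term has standard deviation $\gtrsim(T\ep^{d-2})^{-1/2}$ for small $\ep$. For $d\geq3$, the error is negligible in comparison as soon as $T\ep^{d-2}/\log^3T\to\infty$. For $K\geq0$, the positivity argument of Section 3 shows that $T\ep^{d-2}\to\infty$ is necessary.

The second example concerns balls of $B^\beta_{u,v}$ with $u<2$. \citet{deo22} proved on the torus that they are pregaussian for $\beta>d/2-1$ and Donsker for $\beta>d/u-1$, and asked what happens in between. The threshold turns out to be $(d-2)/u$.

\begin{corollary}
Let $1\leq u<2$, $1\leq v\leq\infty$ and $\beta>0$, and let $\FF$ be the intersection of $\CC_C^\infty$ with the unit ball of $B^\beta_{u,v}$. Then $\FF$ is Donsker if $\beta>(d-2)/u$, and it is not Donsker if $\beta<(d-2)/u$.
\end{corollary}

\begin{proof}
Let $\beta>(d-2)/u$. By the Besov embeddings we may assume $u>1$, and $\FF$ is bounded in $\|\cdot\|_*$ because $\beta-d/u+d/2>d/2-2$. So the boundary terms in (\ref{eq:dynkin}) are $O(\Lambda)$ on $\Omega_T$.

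Write $f=\sum_Rg_R\ast f^R$ on the torus. Here $f^R$ are the Littlewood--Paley pieces of $f$, so that $\|f^R\|_{L^u}\lesssim R^{-\beta}$, and $g_R$ is a trigonometric polynomial with bounded coefficients in boundedly many shells near $R$. Let $u'$ be the conjugate exponent of $u$, and let $h_{R,x}$ be the vector $h^f$ for $f=g_R(\cdot-x)$. Then $|h_{R,x}|\lesssim R^{d/2-1}\leq\kappa_R^{1/2}$, and H\"older's inequality gives
$$
\E\,\one_{\Omega_T}\|S_T-\W_T^T\|_\FF\lesssim\Lambda+\sum_RR^{-\beta}\sup_x\|\Delta_T(h_{R,x})\|_{u'} .
$$
Interpolate between Doob's bound in $L^2$ and Theorem \ref{thm:mart}(i) in a fixed higher $L^p$. For $0<\gamma<1/u'$ this yields
$$
\|\Delta_T(h_{R,x})\|_{u'}\lesssim\Lambda^{3/2}\,T^\gamma\kappa_R^{1-\gamma}.
$$
If $\gamma$ is close to $1/u'$, the series converges. Its sum is $o(\sqrt T)$, since $1/u'<1/2$. In the same decomposition of $\W_1$, the $R$-th term has expected norm $\lesssim R^{d/2-1-\beta}$, so $\W_1$ is tight. Hence $\FF$ is Donsker.

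Now let $\beta<(d-2)/u$, and fix $\gamma\in(\beta u,d-2)$. The path $X_{[0,t]}$ is H\"older continuous of every order below $1/2$, so its $\ep$-neighborhood has volume $O(\ep^\gamma)$. Let $0\leq g_\ep\leq1$ be supported in this neighborhood, equal to one on the path, and have $m$-th derivatives $O(\ep^{-m})$. For $g\in\CC_C^\infty$, the $B^\beta_{u,v}$-norm of $gg_\ep$ is $O(\ep^{\gamma/u-\beta})$ and tends to zero, while $S_t(gg_\ep)\to\int_0^tg(X_s)\dd s$. Thus $\|S_t\|_\FF=\infty$ once the path has entered the interior of $C$.
\end{proof}

\section{Discussion}

\citet{rs10} observed that the empirical process of a diffusion is more regular than the classical one in every dimension, and that the advantage becomes smaller as $d$ grows. Theorems \ref{thm:lower} and \ref{thm:main} quantify this for the unsmoothed process. For $d\geq3$ the occupation measure is Gaussian down to the spatial scale $t^{-1/(d-2)}$, at which a typical ball is visited a bounded number of times. For $n$ iid observations the corresponding scale is $n^{-1/d}$.

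For symmetric processes with local times, the generalized second Ray--Knight theorem \citep{ekmrs00} expresses the occupation field through a Gaussian free field and its square. When local times do not exist, the square is replaced by a Wick square; see \citet{mr96}. In dimension three, the variance of the Wick square tested against $f$ is of order $\|f\|^2_{H^{-1/2}}$, which agrees with the order $d/2-2$ in Theorem \ref{thm:single}. This comparison plays no role in the proofs. The isomorphism requires symmetry, and the Wick square does not exist for $d\geq4$. Equation (\ref{eq:sde}) is free of both restrictions.

Some points remain open. At $\beta=d-2$ the optimal error is only located between $\log t$ and $\log^{5/2}t$. For $\beta>d-2$ the lower bound $\log t$ uses the supremum over time, so a smaller error may be possible at a single time. We have not tried to minimize the number of derivatives of $b$ and $\sigma$ that are used. Finally, Theorem \ref{thm:single} leads to sufficient conditions for arbitrary classes, but not to a characterization of all Donsker classes.

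\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{theorem}{0}
\setcounter{equation}{0}

We prove Lemma \ref{lem:structure}. The first step is the standard parametrix construction for oscillating data. Write $\pw_k(x)=\e^{\mathrm ik\cdot x}$, and extend $U$ to complex functions by linearity.

\begin{lemma}\label{lem:wkb}
For every $m\geq1$ there is $m'$ with the following property. If $k\in\Z^d$ and $w$ is smooth and supported in $D$ with $\|w\|_{\CC^{m'}}\leq1$, then $U(w\pw_k)=R_k^{-2}q\,\pw_k+r$, where $q$ is supported in $D$, $\|q\|_{\CC^m}\lesssim1$, and
$$
\|r\|_{\CC^m(D)}+\|r/V\|_{\sup}+\|\sigma^\top\nabla r\|_{\sup}\lesssim R_k^{-m}.
$$
\end{lemma}

\begin{proof}
For $k\neq0$ we have $A(q\pw_k)=(-\frac12k^\top ak\,q+A_kq)\pw_k$, where
$$
A_kq:=Aq+\mathrm i\,(ak)\cdot\nabla q+\mathrm i\,(b\cdot k)q .
$$
Put $q_0:=2w/(k^\top ak)$ and $q_{j+1}:=2A_kq_j/(k^\top ak)$. By ellipticity on $D$,
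$$
\|q_j\|_{\CC^n}\lesssim|k|^{-j-2}\|w\|_{\CC^{n+2j}}.
$$
The function $g:=\pw_k\sum_{j\leq2m}q_j$ satisfies $w\pw_k=-Ag+z$ with $z:=\pw_kA_kq_{2m}$. If $m'$ is large, then $\|z\|_{\CC^m}\lesssim|k|^{-m}$. By uniqueness, $U(-Ag)=g-\mu(g)$. So the decomposition holds with $r=Uz-\mu(g)$. As $\varrho$ is smooth, integration by parts gives $|\mu(g)|\lesssim|k|^{-m}$. For $k=0$ take $g=0$ and $z=w$.

The bounds on $r/V$ and $\sigma^\top\nabla r$ now follow from (II). The bound in $\CC^m(D)$ follows from the interior Schauder estimates for the equation $Ar=\mu(z)-z$ \citep[Chapter 6]{gt01}.
\end{proof}

We also use Schur's test. If $(s_{kl})$ is a symmetric matrix and $\sum_l|s_{kl}|w_l\leq\lambda_kw_k$ for some positive weights $w_k$, then
$$
\Big|\sum_{k,l}s_{kl}h_kh'_l\Big|^2\leq\sum_k\lambda_kh_k^2\ \sum_l\lambda_l(h'_l)^2 .
$$

\begin{proof}[Proof of Lemma \ref{lem:structure}]
By Lemma \ref{lem:wkb}, for any prescribed $m$ we can write
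$$
\xi_k=v_k^+\pw_k+v_k^-\pw_{-k}+z_k,
$$
where $v_k^\pm$ are supported in $D$ and bounded in $\CC^m$, and $\|z_k\|_{\sup}+\|z_k\|_{\CC^m(D)}\lesssim R_k^{-m}$. In particular, $z_k\pw_{-k}$ is bounded in $\CC^m(D)$. Therefore
$$
\xi_k\cdot\xi_l=\sum_{j=\pm k\pm l}w_{kl}^j\,\pw_j+z_k\cdot z_l ,
$$
with four amplitudes $w_{kl}^j$ which are supported in $D$ and bounded in $\CC^m$. Note that $R_j\gtrsim[k,l]$ for these $j$, and that $R_kR_l\gtrsim[k,l]$. Take $m$ large, and apply Lemma \ref{lem:wkb} to the four oscillating terms and (II) to the last one. We obtain
\begin{equation}\label{eq:entries}
|\mu(\xi_k\cdot\xi_l)|\lesssim[k,l]^{-4d},\qquad|\Gamma_{kl}|\lesssim[k,l]^{-2}+V[k,l]^{-4d},
\end{equation}
and, uniformly on $E$,
\begin{equation}\label{eq:nentries}
n_{kl}^i=\sum_{j=\pm k\pm l}R_j^{-1}\tilde w_{kl}^{ij}\,\pw_j+O\big([k,l]^{-4d}\big),
\end{equation}
where the $\tilde w_{kl}^{ij}$ are supported in $D$ and bounded in $\CC^{d+1}$.

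Schur's test with the weights $R_k^{1-d}$ and (\ref{eq:sum2}), and with constant weights for the term involving $V$, gives (c). With the weights $R_k^{1/2-d}$ and (\ref{eq:sum1}) it gives (d). For (e), fix $l$ and a choice of signs. By integration by parts, the functions $\tilde w_{kl}^{ij}\pw_j$, indexed by $k$, have a Gram matrix in $L^2(D)$ with entries $O((1+|k-k'|)^{-d-1})$. This matrix is bounded on $\ell^2$, which settles the main terms of (\ref{eq:nentries}). The remainder is handled by the Cauchy--Schwarz inequality.

The coefficients $((1-\zeta)\phi_k)_j$ decay faster than any power of $[k,j]$. Hence the covariance matrix of the second term of $M^k_1$ has entries $O([k,l]^{-4d})$. Since $\xi_k$ is bounded, the first part of (a) follows, and (\ref{eq:entries}) gives
\begin{equation}\label{eq:Sigma}
|\Sigma_{kl}|\lesssim[k,l]^{-4d}.
\end{equation}
By Lemma \ref{lem:wkb}, $|Uf|\lesssim V\sum_k|f_k|R_k^{-2}\lesssim V\sum_RR^{d/2-2}\|f\|_{(R)}$. This completes (a).

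It remains to prove (b). By (\ref{eq:Sigma}), $\Sigma$ is bounded. Put $\|g\|_{-1}^2:=\sum_jR_j^{-2}g_j^2$ and $f:=\sum_kR_kh_k\phi_k$. Then $\|f\|_{-1}=|h|$ and
$$
\langle h,\Sigma h\rangle=\|\zeta f\|_\G^2+\|(1-\zeta)f\|_{-1}^2 .
$$
So the lower bound follows once we show $\|\zeta f\|_{-1}\lesssim\|\zeta f\|_\G$. On the torus, $f$ has Lebesgue mean zero, and this is (\ref{eq:varlower}) for test functions $g$ of mean zero. In $\R^d$, a test function supported outside $D$ first gives $|\mu(\zeta f)|\lesssim\|\zeta f\|_\G$. Then apply (\ref{eq:varlower}) to periodic test functions multiplied by a fixed cut-off which equals one on $D$.

The decay of $\Sigma^{-1}$ is of the type established by \citet{jaf90}, and here it has a short proof. Fix $l$, and let $w$ be the diagonal matrix with entries $w_k=(\lambda+[k,l])^{2d+1}$, where $\lambda\geq1$. Then $|w_k/w_{k'}-1|\lesssim[k,k']^{2d+1}/\lambda$. By (\ref{eq:Sigma}), the operator norm of $w\Sigma w^{-1}-\Sigma$ is $O(1/\lambda)$. For a large fixed $\lambda$, the matrix $w\Sigma^{-1}w^{-1}$ is therefore bounded, uniformly in $l$ and $N$. Its $(k,l)$ entry gives $|(\Sigma^{-1})_{kl}|\lesssim[k,l]^{-2d-1}$.
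\end{proof}

\end{document}
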